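# An existence h-principle for closed $G_2$ structures in non-zero cohomology classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed 2-connected 7-manifold whose first Pontryagin class is not torsion. We show that every non-zero class in $H^3(M,\mathbb R)$ is represented by a closed $G_2$ structure. If $b_3(M)\ge2$, the homotopy class of the structure can be prescribed as well. These results follow from an existence h-principle on closed spin 7-manifolds which have as a connected summand a non-trivial $S^3$-bundle over $S^4$ with zero Euler class.

## §0. Introduction

Let $M$ be a closed 7-manifold. A metric with holonomy $G_2$ on $M$ is given by a definite 3-form which is closed and coclosed. Joyce [17] proves that such forms are locally parametrized, modulo diffeomorphisms, by their classes in $H^3(M,\mathbb R)$. Goto [15] obtains the smoothness of this deformation space from a general theory of closed forms with values in an orbit of the general linear group. Both start from a given closed form. So do Hitchin's variational principle [16] and Bryant's Laplacian flow [6], which work among the closed $G_2$ structures in a fixed class. Hence a basic problem is to decide which manifolds, and which classes, carry a closed $G_2$ structure (see [10, §3.3] and [14]).

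On open manifolds the problem is solved by Gromov's h-principle [12]. On closed manifolds, h-principles are proved by Crowley and Nordström for coclosed $G_2$ structures [7] and by Mayther for closed split $G_2$ forms [18]. Closed $G_2$ structures on closed manifolds come instead from particular constructions, such as those in [13] and [17].

A closed manifold with holonomy $G_2$ is spin, has finite fundamental group and has $p_1\neq0$ in real cohomology [17]. We shall show that for 2-connected manifolds these conditions already imply the existence of closed $G_2$ structures.

**Theorem 1-3.** *Let $M$ be a closed 2-connected 7-manifold with $p_1(M)\ne0$ in $H^4(M,\mathbb R)$. Then every non-zero class $a\in H^3(M,\mathbb R)$ contains a closed $G_2$ structure. If $b_3(M)\geq2$, every $G_2$ structure on $M$ is homotopic to a closed one in the class $a$.*

This is deduced from theorem 1-2, which allows any fundamental group. We obtain nothing for the class $a=0$, or for 2-connected manifolds with torsion $p_1$ such as $S^7$.

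The plan of the proof is borrowed from Borman, Eliashberg and Murphy [3]: we solve the problem outside standard holes, and then join all the holes to one special model. The description of definite forms by taming 2-forms is taken from Donaldson [9]. The degenerate forms which we use are limits of the semi-flat forms of Baraglia [2]. Our model has a circle action whose fixed set is a Lagrangian submanifold of $\mathbb R^6$, as in Atiyah and Witten [1]. This Lagrangian is an explicit non-compact analogue of the Maslov zero $S^1\times S^2$ of Ekholm, Eliashberg, Murphy and Smith [11].

In section 1 we state the theorems, and in section 2 we collect some linear algebra. In section 3 we construct a closed form which is definite outside finitely many boxes. Section 4 is devoted to the model. In section 5 we use the model to fill the boxes and prove theorem 1-2. In section 6 we treat 2-connected manifolds.

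## §1. Closed $G_2$ structures

We use coordinates $x=(x_1,x_2,x_3)$ on $\mathbb R^3$ and $q=(s,y_1,y_2,y_3)$ on $\mathbb R^4$. The indices $(i,j,k)$ always form a cyclic permutation of $(1,2,3)$. Put
$$\omega^0_i=ds\wedge dy_i+dy_j\wedge dy_k,\qquad v=-dx_1\wedge dx_2\wedge dx_3,$$
$$\phi^\flat=\sum dx_i\wedge\omega_i^0,\qquad \phi^0=\phi^\flat+v .$$
We write $\rho=|x|$, and denote by $\sigma$ the closed 2-form on $\mathbb R^3\setminus0$, pulled back from $S^2$, with $v=\rho^2d\rho\wedge\sigma$. The closed ball of radius $c$ in $\mathbb R^3$ is $B^3(c)$, and $B^3=B^3(1)$.

**Definition 1-1.** A 3-form on $\mathbb R^7$ is *definite* if it lies in the $GL(7,\mathbb R)$-orbit of $\phi^0$, and *marginal* if it lies in the orbit of $\phi^\flat$. A *$G_2$ structure* is a smooth 3-form $\phi$ which is definite at each point. It is *closed* if $d\phi=0$.

Definiteness is an open condition. A definite form $\phi$ determines a metric and an orientation, and $-\phi$ determines the opposite orientation. The space of definite forms with a given orientation is homotopy equivalent to $\mathbb{RP}^7$. A 7-manifold has a $G_2$ structure if and only if it is spin.

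For $m\geq1$ let $X_m$ be the total space of the $S^3$-bundle over $S^4$ with Euler class $0$ and $p_1=\pm4m$.

**Theorem 1-2 (Existence h-principle).** *For every $m\ge1$ there is a sign $\varsigma_m$ with the following property. Let $M=M'\# X_m$, where $M'$ is a closed connected spin 7-manifold. Let $a\in H^3(M,\mathbb R)$ be a class whose component $a_X\in H^3(X_m,\mathbb R)$ is non-zero. Orient $M$ so that $\varsigma_m\langle a_X\cup p_1,[X_m]\rangle>0$. Then every $G_2$ structure inducing this orientation is homotopic to a closed $G_2$ structure in the class $a$. The latter can be chosen with arbitrarily large volume.*

**Theorem 1-3.** *Let $M$ be a closed 2-connected 7-manifold with $p_1(M)\ne0$ in $H^4(M,\mathbb R)$. Then every non-zero class $a\in H^3(M,\mathbb R)$ contains a closed $G_2$ structure. If $b_3(M)\geq2$, every $G_2$ structure on $M$ is homotopic to a closed one in the class $a$.*

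## §2. Preliminary results

For a marginal form $\phi$, the kernel of the quadratic form $u\mapsto i_u\phi\wedge i_u\phi\wedge\phi$ is a 3-plane $A$. For $\phi^\flat$ it is $\mathbb R^3$. We write $\alpha(A)$ for the value of a 3-form $\alpha$ on an oriented orthonormal basis of $A$, with respect to a background metric. The orientation is fixed by the next lemma; for $\phi^\flat$ it is given by $v$.

**Lemma 2-1.** *(1) Near a marginal form $\phi$ there is a smooth function $P$ on $\wedge^3$ which is positive exactly on the definite forms, vanishes on the marginal ones, and satisfies $dP_\phi(\alpha)=\alpha(A)$.*

*(2) For $\phi$ in a compact set of marginal forms there is a constant $C$ such that $\phi+\alpha$ is definite whenever $\alpha(A)>C|\alpha|^2$.*

*Proof.* We sort 3-forms by their degree in $dx$. The tangent space of the orbit at $\phi^\flat$ contains the forms of degree $0$, since these are sums of terms $\theta\wedge\omega_i^0$. It contains those of degree $1$, by the action of $\mathfrak{gl}(3)\oplus\mathfrak{gl}(4)$.

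In degree $2$ it contains the image of the map $(u_i)\mapsto(I_ju_k-I_ku_j)$ of $(\mathbb R^4)^3$, where the $I_i$ are the complex structures of the $\omega^0_i$. Putting $u_i=I_iw_i$, the kernel is given by $w_j=-w_k$, so this map is bijective.

Hence the orbit is a hypersurface with tangent space $\{\alpha(A)=0\}$. On the transversal line $\phi^\flat+cv$ the form is definite exactly for $c>0$. This gives (1). Taylor's formula gives (2), since the inequality forces $|\alpha|<1/C$. ∎

A *triple* on an oriented 4-manifold $Q$ consists of three 2-forms $\omega=(\omega_1,\omega_2,\omega_3)$, not necessarily closed, which are pointwise equivalent to $\omega^0$ under $GL^+(3)\times GL^+(4)$. At a point the triples form an open set homotopy equivalent to $SO(3)$. On $\mathbb R^3\times Q$ we put
$$\phi^\flat_\omega=d\Big(\sum x_i\omega_i\Big),\qquad\phi_\omega=\phi^\flat_\omega+v .$$

**Lemma 2-2.** *The following forms are marginal, with $A=\mathbb R^3$ oriented by $v$:*

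1. *$\phi^\flat_\omega$, for any triple $\omega$;*
2. *$d(\sum x_i\omega_i^{t(\rho)})$, for a homotopy of triples $\omega^t$ on a compact $Q$, if $|\rho\, t'(\rho)|$ is small;*
3. *$d\sum x_i(\lambda\, ds\wedge e^i+e^j\wedge e^k)$, for an oriented coframe $(ds,e^1,e^2,e^3)$ and a function $\lambda(\rho,q)>0$ with $\lambda+\rho\lambda_\rho>0$.*

*Proof.* Each form is $\sum dx_i\wedge\omega_i'$ plus a 3-form on $TQ$, and the latter is removed by a shear which fixes $\mathbb R^3$. So it suffices that $\omega'$ is a triple. This is clear in (1) and (2). In (3) we rotate the indices so that $x=(\rho,0,0)$. Then $\omega_i'=a_i\,ds\wedge e^i+e^j\wedge e^k$ with $a_1=\lambda+\rho\lambda_\rho$ and $a_2=a_3=\lambda$. ∎

We call a pair $(\omega,\psi)$ of a 2-form and a 3-form on $\mathbb R^6$ *tame* if $\theta\wedge\omega+\psi$ is definite on $\mathbb R\oplus\mathbb R^6$, where $\theta$ is the covector of the first factor. This holds if and only if $\psi$ is the real part of a complex volume form whose complex structure is tamed by $\omega$ [9, §2.1]. Tameness is unchanged if $\omega$ and $\psi$ are rescaled independently.

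**Lemma 2-3.** *Let $(\omega,\psi)$ be tame and let $e_1,e_2,e_3$ be a basis of a Lagrangian subspace. Put*
$$\tau=-\sum\psi(\cdot,e_j,e_k)\wedge i_{e_j}\omega\wedge i_{e_k}\omega .$$
*Then $(\omega,\psi+V\tau)$ is tame for all $V\ge0$. The form $\tau$ is unchanged when $\psi$ is replaced by $\psi+V\tau$.*

*Proof.* The form $\phi=\theta\wedge\omega+\psi$ vanishes on the span of $\partial_\theta,e_2,e_3$. Since $G_2$ acts transitively on such 3-planes, we may assume that $\phi=\phi^0$ and that the plane is spanned by $\partial_s,\partial_{y_2},\partial_{y_3}$. The first term of $\tau$ is
$$-\phi(e_2,e_3,\cdot)\wedge\phi(\partial_\theta,e_2,\cdot)\wedge\phi(\partial_\theta,e_3,\cdot).$$
A change of basis of the plane multiplies this by the square of the determinant. Hence it is a positive multiple of $v$, and adding it keeps $\phi$ definite. Each term of $\tau$ is killed by contraction with two of the $e_i$. So the three terms can be added one after another. ∎

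## §3. Reduction to boxes

In the next definition $K$ is an absolute constant given by the proof of proposition 3-2, and $\epsilon_0$ is a small absolute constant fixed in section 5-2. The constant $K$ does not depend on $\epsilon_0$.

**Definition 3-1.** A *box* for a closed 3-form $\phi$ is an embedded product $D\times B$ of a closed cube in $\mathbb R^3$ and a closed ball in $\mathbb R^4$ on which
$$\phi=\phi^0-d(\chi\eta).$$
Here $\chi:B\to[0,1]$, and $\eta$ is a 2-form on $D$ with $d\eta=gv$ and $0\le g\le K$. We require that $\chi$ and $g$ are supported in the interiors, and that $\sup|d\chi|\,\sup|\eta|\le\epsilon_0$.

If $\phi$ is definite outside a disjoint union of boxes, we denote by $\phi^+$ the $G_2$ structure obtained by adding $\chi gv$ in each box.

**Proposition 3-2.** *Let $M$ be a closed connected 7-manifold and $W\subset M$ a compact domain with connected non-empty complement. Let $\phi_1$ be a $G_2$ structure which is closed near $W$, and let $e\in H^3(M,\mathbb R)$ extend $[\phi_1|_W]$. Then there is a closed form $\phi$ in the class $e$, equal to $\phi_1$ on $W$, which is definite outside finitely many disjoint boxes in $M\setminus W$. Moreover $\phi^+$ is homotopic to $\phi_1$.*

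We use Gromov's theorem [12, §§7.2, 10.2]. On an open manifold, the inclusion of the closed $G_2$ structures in a fixed class into all $G_2$ structures is a weak homotopy equivalence. This also holds relative to a compact domain whose complement has no relatively compact component.

*Proof.* *Step 1.* Write $M=M_0\cup(S^6\times[0,1])\cup D^7$ with $W\subset M_0$. By Gromov's theorem we may assume that $\phi_1$ is closed near $M_0\cup D^7$ and represents $e$ there.

The restrictions of $\phi_1$ to thin neighbourhoods of the slices $S^6\times\{t\}$ form a path of $G_2$ structures on $S^6\times(-c,c)$, closed for $t$ near $0$ and $1$. We deform it, with fixed ends, to a path of closed ones, and evaluate along $S^6\times\{0\}$. Thus $\phi_1$ is homotopic to $dt\wedge\omega'_t+\psi_t$ with $d\psi_t=0$.

As $H^3(S^6)=0$, there are 2-forms $\omega_t$ with $d\omega_t=\dot\psi_t$ which equal $\omega_t'$ near the ends. Then $\phi=dt\wedge\omega_t+\psi_t$ extends to a closed form on $M$ in the class $e$.

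*Step 2.* Let $J_t$ be the almost complex structure of $\psi_t$ tamed by $\omega_t'$. Let $\nu$ be a positive $(1,1)$-form multiplied by a non-negative function of $t$ vanishing near the ends, so large that $\omega_t+\nu/2$ tames $J_t$. Then $\tilde\phi=\phi+dt\wedge\nu$ is a $G_2$ structure. It is homotopic to $\phi_1$ because taming forms form a convex set.

The open stars of the vertices in the barycentric subdivision of a fine triangulation of $S^6$ fall into seven families of disjoint sets. Using a partition of unity, and unitary coframes taken from a fixed finite collection, we write $\nu=\sum_{n=1}^{21}\nu_n$. Each $\nu_n$ is supported in one family, and on each star it is a non-negative multiple of a form $\sqrt{-1}\,\zeta\wedge\bar\zeta$ with $\zeta$ of type $(1,0)$.

The form $\tilde\phi$ vanishes on the kernel of $dt\wedge\zeta\wedge\bar\zeta$, and $\tilde\phi+c\,dt\wedge\nu_n$ is definite for all $c\geq-1/2$. So at each point there is a basis in which $\tilde\phi=\phi^0$ and $dt\wedge\nu_n=bv$ with $0\le b\le2$.

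Choose 1-periodic functions $0\le f_n\le25$ with mean $1$ and disjoint supports. Let $F_n$ be a periodic primitive of $1-f_n$. Adding $d\big(h\sum F_n(t/h)\nu_n\big)$ to $\phi$, we obtain
$$\phi=\tilde\phi-\sum f_n(t/h)\,dt\wedge\nu_n+O(h).$$
Let $\epsilon>0$ be given. If the triangulation is fine and $h$ is small, the sum is supported in finitely many disjoint charts, in each of which
$$|\tilde\phi-\phi^0|<\epsilon,\qquad|\phi-\phi^0+bv|<\epsilon .\tag{3-1}$$
Here $b$ is a compactly supported function with $0\le b\le50$.

*Step 3.* Fix a partition of unity $\chi_n$ on $T^4$ supported in the interiors of embedded balls $B_n$, and disjoint cubes $D_n\subset T^3$. Choose $g_n\geq0$ of mean $1$ supported inside $D_n$, and 2-forms $\eta_n$ on $T^3$ with $d\eta_n=(1-g_n)v$. Adding exact forms, we arrange that all $\eta_{n'}$ with $n'\ne n$ are equal to one form $\eta_n^*$ on $D_n$. For large $l$, the periodic form $\beta=\sum\chi_n(q/l)\eta_n(x)$ satisfies
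$$d\beta=v-\sum\chi_ng_nv+O(1/l),$$
$$d\beta=v-d\big(\chi_n(\eta_n^*-\eta_n)\big)\quad\text{on }D_n\times lB_n .$$
Let $\beta_h$ be $h^3$ times the pull-back of $\beta$ by the dilation with factor $1/h$, for a new small $h$. In each chart we add $d(b\beta_h)$ to $\phi$.

Consider the rescaled translates of the sets $D_n\times lB_n$ which meet the support of $b$. They are disjoint. By (3-1), on each of them the new form is within $2\epsilon$ of
$$\phi^0-b_0\,d\big(\chi_n(\eta_n^*-\eta_n)\big),$$
suitably rescaled, where $b_0\in[0,50]$ is a constant. By the Poincaré lemma and a cut-off, we make the two forms equal on a slightly smaller product, with an error $C(l)\epsilon$.

These products are the boxes, with $K=50\max g_n$, provided that we take first $l$ large and then $\epsilon$ small. The form $\phi^+$ is $C^0$-close to $\tilde\phi$, so it is homotopic to $\phi_1$. ∎

## §4. The model

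A box fails to be definite because the 3-discs $D\times\{q\}$ have too little $\phi$-volume. In the model, the function $F$ below measures the $\phi$-volume enclosed by the spheres $\{\rho=\text{const}\}\times\{q\}$, and $F$ becomes very negative.

**Proposition 4-1.** *Let $m\ge1$ and $\Lambda>0$. There are a compact simply connected domain $W\subset X_m$ with connected non-empty boundary, a connected open set $U\subset W$ containing $\partial W$, and a smooth family of closed $G_2$ structures $\phi_\delta$ on $W$, $0<\delta\le\delta_0$, with the following properties.*

*(1) The maps $H^3(W,\partial W)\to H^3(X_m)\to H^3(W)$ are isomorphisms, and $[\phi_\delta]=\delta e$ with $e\ne0$.*

*(2) On $U$ the form $\phi_\delta$ is independent of $\delta$.*

*(3) There are a triple $\omega$ and a function $F$ on $Q_0=[0,2]\times B^3$, and for each $\delta$ an embedding $B^3(\rho_0)\times Q_0\to W$. The preimage of $U$ is $\{s>1\}$, and there the embedding is independent of $\delta$. Wherever $s>1$ or $\rho\ge\delta^{1/2}$,*
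$$\phi_\delta=\phi_\omega+\delta\,d(F_\delta\sigma).$$
*The function $F_\delta(\rho,q)$ vanishes for $s\ge1$. It tends to $F$ as $\delta\to0$, uniformly together with its first derivatives in $q$ and $\log\rho$.*

*(4) $F<-\Lambda$ for $s=0$, and $F(s',y)\le F(s,y)+1$ whenever $s'\le s$.*

The proof occupies the whole of this section.

### §4-1. A Lagrangian submanifold

In this section $(y,p)$ are coordinates on $\mathbb R^6$, with symplectic form $\Omega=\sum dp_i\wedge dy_i$. Let $\ell(y)$ be $\sqrt{1+|y|^2}$, modified far from the origin so that $\ell=|y|$ for large $|y|$. An object has *weight $n$* if for large $|y|$ it is homogeneous of degree $n$ under the dilations of $\mathbb R^6$. A subset is *conical* if it is invariant there. Put
$$x=\ell p,\qquad R=\ell^2,\qquad z=\rho/R,\qquad\psi^\flat=d\Big(\ell^{-1}\sum p_i\,dy_j\wedge dy_k\Big).$$
The forms $\Omega$ and $\psi^\flat$ have weight $2$. On $\mathbb R^6\times S^1$, with angle $\vartheta$, we have for any $\varepsilon>0$
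$$\varepsilon\,d\vartheta\wedge\Omega+\psi^\flat=\phi^\flat_\omega,\qquad\omega_i=\ell^{-2}dy_j\wedge dy_k-\varepsilon\ell^{-1}d\vartheta\wedge dy_i.\tag{4-1-1}$$
This form is marginal, and its planes $A$ are tangent to the fibres $\{y=\text{const}\}$ of $\mathbb R^6$.

We apply lemma 2-1 to $\rho^{-1}\phi^\flat_\omega$ with the metric $\rho^{-2}dx^2+\ell^{-2}dy^2+\varepsilon^2d\vartheta^2$. It shows that $\phi^\flat_\omega+d(f\sigma)$, for $f=f(\rho,y)$, is definite wherever
$$f_\rho>C_1\big(f_\rho^2+(1+z)^{2/3}\rho^{-2}|d_yf|^2\big).\tag{4-1-2}$$
Here $C_1$ is a large constant independent of $\varepsilon$. The factor $(1+z)^{2/3}$ is included for use in section 4-4.

Fix a function $E(z)$ with $E'>0$ for $z>0$, equal to $z^3$ near $0$ and to $1-z^{-1/4}$ for large $z$. For $b(y)\ge0$ we define a smooth exact form
$$\Gamma_b=d\big(bRE(z)\sigma\big).$$
We have $(1+z)^{2/3}(E/z+E')^2\le CE'$ and $|db|^2\le C\|b\|_{C^2}\,b$. Hence, if $\|b\|_{C^2}$ is small, $f=bRE(z)$ satisfies (4-1-2) wherever $b>0$ and $\rho>0$. At $x=0$ we have $\Gamma_b=3bR^{-2}v$. So $(\Omega,\psi^\flat+\Gamma_b)$ is tame wherever $b>0$.

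**Lemma 4-1-1.** *Let $N\geq0$. There are a $C^2$-small compactly supported function $\kappa(y)\ge0$ and a properly embedded conical Lagrangian $L=L_0\sqcup P_1\sqcup\dots\sqcup P_N$, on which $z$ is bounded and $\psi=\psi^\flat+\Gamma_\kappa$ restricts to a volume form, such that:*

1. *$P_n\cong\mathbb R^3$, and $L_0$ is $S^1\times S^2$ minus a point. The integral of $\sum p_idy_i$ over a generator of $H_1(L_0)$ is non-zero.*
2. *A sphere generating $H_2(L_0)$ bounds a ball $B_0$. Its interior misses $L_0$ and meets each $P_n$ transversally once, always with the same sign. Along the sphere, $T\mathbb R^6/(TL_0+TB_0)\cong TS^2$.*
3. *No point of $L$ lies over some conical neighbourhood $Y$ of the far end of the negative $y_3$-axis.*
4. *Over the far ends of the positive $y_1$-axis and the positive $y_3$-axis, $L$ is a union of graphs of differentials $df_n$ with $f_n$ homogeneous. Let $\epsilon_n=\pm1$ compare the orientations $\psi$ and $dy_1\wedge dy_2\wedge dy_3$ on these graphs. Then $\sum\epsilon_nf_n$ is positive on the first axis and negative on the second.*

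*Proof.* *Step 1: four graphs.* On the graph of $df$ we have
$$\psi^\flat=\ell^{-1}(\mathcal Lf)\,dy_1\wedge dy_2\wedge dy_3,\qquad\mathcal Lf=\Delta f-\ell^{-1}\nabla\ell\cdot\nabla f .$$
Write $y'=(y_1,y_2)$, take $0<c<1/(10N+10)$, and put
$$u=|y'|^2+\tfrac14(1-y_3^2),\qquad w=5|y'|^2+2(y_3+2)+c\,y_3\ell,$$
$$w_-=-\tfrac34|y'|^2+\tfrac12y_3^2,\qquad w_+=w_-+w .$$
With $\ell=\sqrt{1+|y|^2}$, direct computation gives
$$\mathcal Lu\ge\tfrac32,\qquad\mathcal Lw_-\le-\tfrac12,\qquad\mathcal Lw_+\ge5,\qquad\partial_3w>0 .$$
Let $\mathcal U=\{y_3\ge-\sqrt{1+4|y'|^2}\}$, whose boundary is a component of $\{u=0\}$. On $\mathcal U$ we have $w\ge|y'|^2+2-c(2+5|y'|^2)>0$.

Suppose that $dw_\pm=t\,du$ at a point of $\mathcal U$, where $|t|\le1$, and $|t|=1$ unless the point lies on $\partial\mathcal U$. For $w_-$, the third component gives $y_3=0$. Then $|t|=1$, and so $y=0$. For $w_+$, the first two components give $y'=0$. Then $y_3\geq-1$ and $\partial_3w_+>y_3+2>|y_3|/2$, which is a contradiction.

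The same arguments apply, for $y\neq0$, to the homogeneous leading parts of these functions. Hence the signs and the intersection properties persist when the lower order terms of $\ell,u,w$ are cut off at a large radius. We do this.

*Step 2: folding.* We join the graphs of $\pm du$ along $\partial\mathcal U$, and the graphs of $dw_\pm$ along $\{w=0\}$. Let $f_\pm$ denote either pair of functions, and put $f=f_+-f_-$.

Choose a function $t(\xi)$ equal to $0$ for $\xi\le-1$ and to $1$ for $\xi\ge1$, with $t'>0$ in between. Put $a(\xi)=\xi^2-a_0$, where $a_0$ is determined by $\int at'd\xi=0$. For small $\epsilon>0$ let
$$G(y,\xi)=f_-+t(\xi)f-\epsilon R\int_{-1}^\xi at'\,d\xi .$$
Near the edge we replace the two graphs by
$$\{(y,\partial_yG(y,\xi))\mid f(y)=\epsilon R\,a(\xi)\}.$$
On this set $\partial_\xi G=0$, so it is Lagrangian. It agrees with the graphs for $|\xi|\ge1$. Its two points over a given $y$ have parameters $\pm\xi$, and they are distinct for $\xi\neq0$ because $df\neq0$.

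Put $\mathbf n=df-\epsilon a\,dR$. On this set $\mathbf n=2\epsilon\xi R\,d\xi$, and so, with the Euclidean norm and star operator,
$$\ell\,\psi^\flat=\big(t'+2\epsilon\xi R\,|\mathbf n|^{-2}\mathcal LG\big)\,d\xi\wedge*\mathbf n .$$
The second term in the bracket is positive for $\xi$ near $\pm1$. Elsewhere on $[-1,1]$ it is dominated by $t'$. So $\psi^\flat$ vanishes nowhere on the set.

We obtain an immersed $\mathbb R^3$ over a small enlargement of $\mathcal U$, whose only double point is the origin. We also obtain an embedded $P\cong\mathbb R^3$ over a small enlargement of $\{w\ge0\}$. By step 1 they meet only at the origin.

*Step 3: surgery.* Take $\kappa$ with $\kappa(0)>0$, so small that $\psi$ is still a volume form on both. At the origin, $\psi$ is a positive multiple of $\operatorname{Im}(d\zeta_1\wedge d\zeta_2\wedge d\zeta_3)$, where $\zeta=y+\sqrt{-1}\sqrt{3\kappa(0)}\,p$.

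Near the origin the three sheets are linear, with slopes $(2,2,-\frac12)$, $(-2,-2,\frac12)$ and $(-\frac32,-\frac32,1)$. So they are products of lines in $\mathbb C$, with angles $\alpha_i,\beta_i,\gamma_i$ respectively, which we can choose to satisfy
$$\alpha_i<\beta_i<\gamma_i<\alpha_i+\pi,\qquad0<\sum\alpha_i<\pi<\sum\beta_i<\sum\gamma_i<2\pi .$$
These conditions define a convex set. On it the three planes are transverse and $\psi(0)$ is non-zero on each. It contains the point $\alpha_i=\pi/6$, $\beta_i=\pi/2$, $\gamma_i=7\pi/12$.

We rotate the three sheets to these angles inside a tiny ball. For each sheet we use a Hamiltonian $\chi(|\zeta|)\sum c_i|\zeta_i|^2$, with $\chi$ varying slowly in $\log|\zeta|$. At each radius the sheets are then $C^1$-close to a configuration in the convex set. Hence they stay disjoint away from the origin, and $\psi$ stays non-zero on them.

We now perform Lagrangian surgery [19] on the first two sheets, replacing them by $\{c(\xi)n\mid n\in S^2\subset\mathbb R^3\}$. Here $c$ is an embedded curve in the sector $\pi/6\le\arg\le\pi/2$, which avoids $0$ and coincides with the two rays outside a tiny disc. On this neck
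$$\operatorname{Im}(d\zeta_1\wedge d\zeta_2\wedge d\zeta_3)=\tfrac13\,d\operatorname{Im}(c^3)\wedge\mathrm{vol}_{S^2}.$$
The curve $c^3$ runs along the imaginary axis and passes to the left of $0$. So we can choose $c$ with $(\operatorname{Im}c^3)'\ne0$.

The result is $L_0$, and it is disjoint from $P$. The integral in (1) is close to $\pm2u(0)\neq0$. The ball $B_0=c(0)B^3$ meets $P$ transversally at the origin. The quotient in (2) at the point $c(0)n$ is $\sqrt{-1}\,c(0)n^\perp$, so it is $TS^2$.

*Step 4.* On $P\cong\mathbb R^3$ there is a function of weight $2$ without critical points, for instance a coordinate times a smoothed radius. Extend it to a Hamiltonian of weight $2$. Its vector field is nowhere tangent to $P$. So the images of $P$ at $N$ distinct small times are disjoint, and we call them $P_n$.

Property (3) holds because $w<0$ near the far end of the negative $y_3$-axis. In (4), $\sum\epsilon_nf_n$ is close to $2u+Nw$. This is positive on the $y_1$-axis and equals $(Nc-\frac12)y_3^2<0$ on the positive $y_3$-axis. ∎

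### §4-2. A circle fibration

We orient $L$ by $\psi$. Its normal bundle is isomorphic to $T^*L$, hence trivial. So $L$ has defining functions $\mu_1,\mu_2,\mu_3$ of weight $2$. Near $L$, the form $\Omega$ has a primitive which vanishes at the points of $L$. We write it as $\sum\mu_ie^i$, with 1-forms $e^i$ of weight $0$. They restrict to a coframe on $L$, which we may assume to be positively oriented. Put
$$\tau=-\sum e^i\wedge d\mu_j\wedge d\mu_k .$$
Along $L$, and modulo $d\mu_1\wedge d\mu_2\wedge d\mu_3$, this is a positive multiple of the form in lemma 2-3 for the dual frame $e_i$ of $TL$. Adding $d(h|\mu|^2)$ to the primitive changes $\tau$ along $L$ by $-6h\,d\mu_1\wedge d\mu_2\wedge d\mu_3$. So we can make it exactly such a multiple.

Let $\bar e_i$ be the $y$-component of $e_i$. Where $\kappa=0$, the formula of lemma 2-3 shows that $\tau(A)$ is a positive multiple of $\sum|\bar e_j\times\bar e_k|^2$. If this sum vanished, $\psi^\flat$ would vanish on $TL$. Hence
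$$\tau(A)>0\quad\text{on }L\cap\{\kappa=0\}.\tag{4-2-1}$$

We recall the Gibbons–Hawking description of flat $\mathbb C^2$. Let $\mu:\mathbb C^2\to\mathbb R^3$ be the Hopf map and $\theta$ the standard connection form, with $d\theta=*d(1/2|\mu|)$. The forms
$$\lambda_i=-\mu_i\theta-\frac{\mu_jd\mu_k-\mu_kd\mu_j}{2|\mu|}$$
are smooth on $\mathbb C^2$. Their derivatives $d\lambda_i=\theta\wedge d\mu_i-d\mu_j\wedge d\mu_k/2|\mu|$ are the constant hyperkähler forms.

Take the circle bundle over $\mathbb R^6\setminus L$ which restricts to this Hopf bundle on each normal sphere. Near $L$ it is the Hopf bundle twisted by a circle bundle over $L$. So it is completed by a copy of $L$ to a smooth 7-manifold $\widehat W$, with a circle action and a smooth quotient map $\pi:\widehat W\to\mathbb R^6$. We omit $\pi^*$ from the notation.

We shrink $Y$ so that it avoids the support of $\kappa$ and the projection of a tubular neighbourhood of $L$. For a large constant $C_0$, the set $O=\{z\ge C_0\}\cup\{y\in Y\}$ is contractible and disjoint from $L$. We choose a connection form $\theta$ of weight $0$ which is $d\vartheta$ over $O$. Near $L$ we take it to be the standard form twisted by a connection on $L$.

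**Lemma 4-2-1.** *There is a closed smooth form $\Phi=\theta\wedge\Omega+\gamma$ of weight $2$ on $\widehat W$, where $\gamma$ is a form on $\mathbb R^6\setminus L$, such that:*

1. *near $L$ we have $\gamma=\tau/2|\mu|+O(1)$, and $\Phi-d\sum\lambda_i\wedge e^i$ is a smooth form on $\mathbb R^6$;*
2. *on $O$ we have $\gamma=d(F_1\sigma)$, where $F_1(y)$ has weight $2$ and vanishes on $Y$;*
3. *$\gamma(A)\ge0$ wherever $\kappa=0$;*
4. *$F_1$ is negative on the far end of one of the two axes in lemma 4-1-1 (4).*

*Proof.* Near $L$ the form $d\sum\lambda_i\wedge e^i$ is smooth on $\widehat W$. It equals $\theta\wedge\Omega+\gamma_{\rm loc}$ with $\gamma_{\rm loc}=\tau/2|\mu|+O(1)$. Let $\chi_L$ be a cut-off equal to $1$ near $L$. Then $\Xi=d(\theta\wedge\Omega+\chi_L\gamma_{\rm loc})$ is a smooth closed 4-form on $\mathbb R^6$ which vanishes on $O$.

Let $\sigma_*$ be $\sigma$ multiplied by a function of $z$ which is $0$ near $0$ and $1$ for $z\ge C_0$. Thus $d\sigma_*/4\pi$ is a Thom form for the projection to $y$. Let $H$ be the homotopy operator of the Poincaré lemma with compact supports in the fibres [4, §6], taken in the coordinate $x/R$. It acts fibre by fibre and preserves weights; we enlarge $C_0$ if necessary. Then $\Xi=d(H\Xi-dF_0\wedge\sigma_*)$ for a function $F_0(y)$ of weight $2$ vanishing on $Y$. The form
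$$\gamma_0=\chi_L\gamma_{\rm loc}-H\Xi+dF_0\wedge\sigma_*$$
makes $\theta\wedge\Omega+\gamma_0$ closed, and it satisfies (1) and (2).

Let $\chi'$ be a cut-off of weight $0$, equal to $1$ near $L$ and supported in a very thin tube. Put $\gamma'=(1-\chi')\gamma_0$, and let $4\pi F'$ be its integral over the fibres. We define
$$\gamma=\gamma_0-d(H\gamma'+F'\sigma_*).$$
Then (1) and (2) still hold, and $\gamma$ agrees with $\chi'\gamma_0$ on the fibres. By (4-2-1) we have (3).

The form $\gamma+d\theta\wedge\sum p_idy_i$ is closed off $L$, and it agrees with $\gamma$ on the fibres. Near the two axes we apply Stokes' theorem along the fibres of $\{z\le C_0\}$, with small balls around $L$ removed. The outer spheres contribute $4\pi\,dF_1$. In the limit the small spheres contribute $2\pi\epsilon_ndf_n$, up to a common sign. All the functions involved are homogeneous, so
$$4\pi F_1=\int_{\rm fibre}\chi'\gamma_0\ \pm\ 2\pi\sum\epsilon_nf_n ,$$
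with the same sign on both axes. As $\gamma_0=O(1/|\mu|)$, the integral is small compared with $R$ when the tube is thin. The sum has opposite signs on the two axes. This gives (4). ∎

Let $Y_0$ be an open ball with closure in $Y$. Choose $\chi(y)\geq0$ which vanishes exactly on $\overline Y_0$ and equals $1$ outside a compact subset of $Y$. Choose $c_2>0$ so that $F_1+c_2R$ is still negative on the axis in (4). We put
$$\phi=\psi+\varepsilon(\Phi+c_2\Gamma_\chi).$$
This is a closed form of weight $2$ on $\widehat W$. Over $O$ it is
$$\phi=\phi^\flat_\omega+d(f\sigma),\qquad f=\varepsilon F_1+bRE(z),\qquad b=\kappa+\varepsilon c_2\chi.\tag{4-2-2}$$

**Lemma 4-2-2.** *For small $\varepsilon>0$, the form $\phi$ is definite wherever $y\notin\overline Y_0$. On this part of $O$, the function $f$ satisfies (4-1-2) for $\rho>0$.*

*Proof.* Over $Y$ this was shown in section 4-1. On the rest of $O$, the term $\varepsilon F_1$ adds $O(\varepsilon^2z^{-4/3})$ to the right side of (4-1-2). The left side is at least a constant times $\varepsilon z^{-5/4}$. So the inequality holds.

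The remaining region is compact modulo dilations. At points of $L$ we have $\phi=c\,e^1\wedge e^2\wedge e^3+\varepsilon\sum e^i\wedge d\lambda_i$ with $c>0$. This is a constant form on $\mathbb R^3\times\mathbb C^2$. It is definite, because at $\mu\ne0$ it can be written as
$$\varepsilon\theta\wedge\sum d\mu_i\wedge e^i+c\operatorname{Re}\bigwedge_i\Big(e^i+\sqrt{-1}\sqrt{\varepsilon/2c|\mu|}\;d\mu_i\Big).$$

Off $L$ we must show that $(\Omega,\psi+\varepsilon\gamma+\varepsilon c_2\Gamma_\chi)$ is tame. Suppose that this fails along a sequence with $\varepsilon\to0$, at points converging to a point $o$. Recall that $\theta\wedge\Omega+\psi$ is definite where $\kappa>0$ and marginal where $\kappa=0$.

If $o\notin L$, then necessarily $\kappa(o)=0$, and $(\gamma+c_2\Gamma_\chi)(A)>0$ at $o$. This contradicts lemma 2-1 (1).

So let $o\in L$, and put $V=\varepsilon/2|\mu|$. The 3-form is $\psi+V(\tau+O(|\mu|))$. Passing to a subsequence, there are three cases.

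- If $V\to0$, we obtain the same contradiction from (4-2-1).
- If $V$ has a finite positive limit $V_0$, the 3-forms converge to $\psi+V_0\tau$ at $o$. The pair $(\Omega,\psi+V_1\tau)$ at $o$ is tame for small $V_1>0$, by (4-2-1) if $\kappa(o)=0$. By lemma 2-3 it is tame for $V_1=V_0$.
- If $V\to\infty$, we use the coframe $e^i,\ \nu_i=\sqrt V\,d\mu_i$. Since $\sqrt V|\mu|\to0$, the forms $\sqrt V\,\Omega$ converge to $\sum\nu_i\wedge e^i$. The 3-forms converge to $c\,e^1\wedge e^2\wedge e^3-\sum e^i\wedge\nu_j\wedge\nu_k$ with $c>0$. This pair is tame.

The last two cases contradict the openness of tameness. ∎

From now on $\varepsilon$ is fixed.

### §4-3. Topology of the model

For small $\delta$ let $\mathcal D=\{\delta R\le1,\ \delta\rho\le6C_0\}$ and $W=\pi^{-1}(\mathcal D)$, with corners rounded.

**Lemma 4-3-1.** *For a suitable $N$, the manifold $W$ is simply connected and embeds in $X_m$, inducing isomorphisms on $H_3$ and $H_4$. Moreover $[\phi]\ne0$ in $H^3(W,\mathbb R)$.*

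*Proof.* We regard $\mathcal D$ as a ball in $S^6$. The Lagrangian $L$ meets $\partial\mathcal D$ in $N+1$ spheres. By Whitney's embedding theorem they bound a 3-sphere with $N+1$ holes in the complementary ball, compatibly with the orientations. This closes $L\cap\mathcal D$ up to $\overline L\cong S^1\times S^2$. The circle fibration extends to a closed manifold $X\to S^6$ with fixed set $\overline L$.

Both $W$ and $X$ are simply connected, since the quotients are and there are fixed points. The Smith–Gysin sequence [5, III.10] gives
$$H_n(X)\cong H_{n-1}(S^6,\overline L)\cong\widetilde H_{n-2}(\overline L),\qquad2\le n\le4,$$
where a relative cycle corresponds to its preimage. The same holds for $W$. So $X$ is 2-connected, and for both manifolds $H_3$ and $H_4$ are infinite cyclic. They are generated by $S=\pi^{-1}(D)$ and $\Sigma=\pi^{-1}(B_0)$, where $D$ is a disc bounding a generator of $H_1(L_0)$. By lemma 4-1-1 (1),
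$$\int_S\phi=\pm2\pi\varepsilon\int_D\Omega\ne0 .$$

We compute $\langle p_1(X),\Sigma\rangle$ by localization on $\Sigma$. The fixed set consists of $S^2$ and $N$ points of a common sign $\epsilon$. The normal bundle of $L$ in $X$ is a complex 2-plane bundle with weights $(1,1)$. Over $S^2$ it splits into line bundles of degrees $n_1$ and $n_2$, the first being tangent to $\Sigma$. The Hopf map identifies the bundle of homomorphisms between them with the quotient in lemma 4-1-1 (2). Hence $n_2-n_1=\pm2$.

The localization formula for the class $1$ gives $n_1=\epsilon N$. For $p_1$, each point contributes $2\epsilon$ and the sphere contributes $2n_2$. Therefore
$$\langle p_1(X),\Sigma\rangle=4\epsilon N\pm4 .$$
The signs are determined by the local model in step 3 of lemma 4-1-1, so they do not depend on $N$. Hence one of $N=m-1$ and $N=m+1$ gives $\pm4m$. A closed 2-connected 7-manifold with $H^4\cong\mathbb Z$ and $p_1=\pm4m$ is diffeomorphic to $X_m$ away from a point ([20], [8, Theorem 1.2]). ∎

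### §4-4. Shrinking the model

*Proof of proposition 4-1.* The function $F_\infty=\varepsilon F_1+bR$ vanishes on $\overline Y_0$. It decreases monotonically to $-\infty$ along the far end of the axis in lemma 4-2-1 (4).

Take an embedded arc in $\mathbb R^3\times S^1$, with parameter $s\in[0,2]$, which starts far out on this axis, runs inwards along it, and then follows a fixed path into $Y_0\times S^1$. On the arc we have $F_\infty(s')\le F_\infty(s)+M_0$ for $s'\le s$, where $M_0>0$ does not depend on the starting point. We start so far out that $F_\infty<-2M_0\Lambda$.

We thicken the arc to a thin strip $Q_0$, lying over $Y_0$ exactly for $s>1$, and oriented so that (4-1-1) is a triple. Then $F=F_\infty/2M_0$ satisfies (4). Choose $R_1$ so large that $Q_0$ and $\overline Y_0$ lie in $\{R<R_1/2\}$, and that everything is homogeneous for $R\geq R_1$.

We consider $\delta\phi$ on $W$, and rename $\delta x$ as $x$. Put $t=\log(\delta R)\le0$, so that now $z=\rho e^{-t}$. Over $O$ we have
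$$\delta\phi=\phi^\flat_\omega+d(f\sigma),\qquad f=\delta\varepsilon F_1+be^tE(z),$$
and (4-1-2) still holds. For $R\ge R_1$, the function $f$ is independent of $\delta$ in the coordinates $\rho,t,y/|y|$. We make three exact modifications.

*(i) Shortening the cylinder.* The part $\{R\ge R_1\}$ of $\mathbb R^3\times S^1$ is a cylinder over $S^2\times S^1$. On it $\omega_i=\frac12dt\wedge\alpha^i+\alpha^j\wedge\alpha^k$, for a coframe $\alpha^i$ on $S^2\times S^1$. Choose a function $G$ with $G=1$ on $[0,C_0]$, with $G(z)=\text{const}\cdot z^{-1/3}$ for $z\ge2C_0$, and with $-\frac13\le zG'/G\le0$. In the primitive $\sum x_i\omega_i$ we replace $dt$ by $\lambda\,dt$, where
$$\lambda=\big(G(z)/G(\rho)\big)^{n(t)} .$$
Here $n(t)\in[0,1]$ is $0$ for $R\le R_1$ and $1$ for $R\ge e^2R_1$. For small $\delta$ we can choose it so that $\int_{R\ge R_1}e^{n(t)t/3}dt=4$. Then
$$\lambda=1\ \text{ for }z\le C_0,\qquad(1+z)^{-1/3}\le\lambda\le1,\qquad|\rho\lambda_\rho|\le\lambda/3 .$$
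By lemma 2-2 (3) the new form $\tilde\phi^\flat$ is marginal. In the metric of section 4-1 with $dt$ replaced by $\lambda\,dt$, the forms $\rho^{-1}\tilde\phi^\flat$ lie in a fixed compact set. The norm $|d_yf|^2$ grows at most by the factor $(1+z)^{2/3}$. So (4-1-2), with $C_1$ chosen large enough at the outset, gives the inequality of lemma 2-1 (2) with twice the required constant.

For $\rho\ge2C_0$ we have $\lambda=e^{n(t)t/3}$. In the coordinate $\int_0^t\lambda\,dt\in[-4,0]$, this region and the form $\tilde\phi^\flat$ on it are independent of $\delta$.

*(ii) Adding volume.* Choose $h(\rho,y)\in[0,1]$, non-decreasing in $\rho$ and equal to $1$ where $\rho\ge3C_0$ or $R\le R_1/2$. For $R\ge R_1$ we require that it is independent of $y$ and vanishes for $\rho\le2C_0$. We add $c_3\,d(h\rho^3\sigma/3)$.

Since $|d_yh|^2\le Ch$, for small $c_3$ this term also satisfies the inequality of lemma 2-1 (2) with twice the constant, wherever $h>0$. So the sum is definite over $O$, now including $\overline Y_0$. Outside $O$, the term is a perturbation of relative size $O(\delta^2)$ on a fixed compact subset of $\widehat W$. Hence the form is definite on all of $W$.

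*(iii) Cutting off.* On $\{3C_0\le\rho\le6C_0\}$ the form is the sum of $d(f\sigma)$ and the fixed definite form $\tilde\phi^\flat+c_3v$. Here $f$ and $df$ are $O(e^{t})$ in the old metric, and $\lambda\geq e^{t/3}$. For a fixed, very negative $t_0$, we multiply $f$ by a cut-off in $(\rho,t)$ which is $0$ on $\{\rho\ge5C_0,\ t\le t_0\}$ and $1$ outside $\{\rho>4C_0,\ t<t_0+1\}$. On the latter set $d(f\sigma)$ remains $O(e^{2t_0/3})$, so the form remains definite.

The result is $\phi_\delta$. It is independent of $\delta$ on
$$U=\{\rho>5C_0\}\cup\{t>-1\}\cup\{y\in Y_0\}.$$
The manifolds $W$ form a smooth family in $\delta$ which is trivialized on $U$. So we can identify them, keeping $U$ fixed. Property (1) follows from lemma 4-3-1 and Poincaré duality.

Over $Q_0$, for $\rho\leq C_0$ and within $O$, we have $\phi_\delta=\phi^\flat_\omega+c_3v+d(f\sigma)$. There $f/\delta=F_\infty-bRz^{-1/4}$ for large $z$. We rescale $x$ and $\omega$ to make $c_3=1$, and replace the parameter $\delta$ by $2M_0\delta$. This gives (3). ∎

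## §5. Filling the boxes

### §5-1. A long tube

We shall collect the defect of a box in a long thin tube attached to $Q_0$. The next lemma removes the defect by pulling the region $\{F<-\Lambda\}$ along the tube.

Let $F$ and $F_\delta$ be as in proposition 4-1, extended by zero to all $s\ge0$. Let $\omega$ be a triple on $[0,\infty)\times B^3$ which is 1-periodic for $s\ge4$. For small $r$ we put $\delta=r^3/24$ and $\hat F(\rho,q)=F_\delta(r\rho,q)/24$.

Let $Q=[0,T]\times B^3$, where $T\in\frac12+\mathbb Z$ and $6\le T\le Cr^{-3}$. Let $h$ be a function supported in $[4,T-\frac15]\times B^3(\frac14)$, with $-\Lambda/24\le h\le0$ and $|dh|\le C$. We consider
$$\phi=\phi^\flat_\omega+r^2d\big((\rho^3/3+\hat F+h\,k(\rho))\sigma\big),\tag{5-1-1}$$
where $k(\rho)$ is a fixed function equal to $0$ near $0$ and to $1$ for $\rho\ge\frac12$. Let $\phi^+$ be this form without the term $r^2h\,dk\wedge\sigma$.

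**Lemma 5-1-1.** *There is $\rho_1>0$ such that the following holds for all small $r$. Let $Z=\{\rho<\rho_1,\ s<\frac32\}$. On the 7-ball $(B^3\times Q)\setminus Z$ there is a closed $G_2$ structure which equals $\phi$ near the boundary and is homotopic to $\phi^+$ relative to the boundary.*

*Proof.* We first change the marginal form in three successive zones, moving inwards from $\rho=\frac12$. Nothing is changed near $\partial Q$. Constants are independent of $r$.

*Zone 1.* Since $\pi_1(SO(3))=\mathbb Z/2$, there is a homotopy from $\omega$ to $\omega^0$ which is 2-periodic for $s\ge4$. Cutting off its parameter, we get a homotopy from $\omega$ to a triple $\omega'$ which equals $\omega^0$ on $[3,T-\frac1{20}]\times B^3(\frac34)$. We take it to be constant for $s\le2$ and near $\partial Q$. By lemma 2-2 (2), which applies uniformly by periodicity, we pass from $\phi^\flat_\omega$ to $\phi^\flat_{\omega'}$ in a zone $\rho_2\le\rho\le\frac12$.

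*Zone 2.* Choose $l(s)\in[1/2T,1]$, equal to $1$ outside $[3.5,T-\frac15]$, such that $\bar s=\int_0^sl\,ds$ maps $T$ to $5$. For $\rho\le\rho_2$ we replace $ds$ by $\lambda\,ds$ in $\omega'$, where
$$\lambda=l(s)^{n(\rho,y)} .$$
The function $n\in[0,1]$ is non-increasing in $\rho$. It vanishes for $\rho\ge\rho_2$ and for $|y|\ge\frac34$, and it equals $1$ on $\{\rho\le\rho_2/2,\ |y|\le\frac12\}$. By lemma 2-2 (3) the form stays marginal.

The coordinate $\bar s$ identifies $Q_1=[0,T-\frac1{10}]\times B^3(\frac12)$ with $\overline Q=[0,4.9]\times B^3(\frac12)$. Over $Q_1$, for $\rho\le\rho_2/2$, the form is now $\phi^\flat_{\bar\omega}$ for a triple $\bar\omega$ on $\overline Q$ which does not depend on $r$. For $s\le2$ we have $\bar s=s$ and $\bar\omega=\omega$.

*Zone 3.* Fix a diffeomorphism $\Psi_1$ of $\overline Q$, supported in the interior, which preserves $y$, does not increase $\bar s$, and maps $[3.5,4.8]\times B^3(\frac14)$ into $\{F<-\Lambda\}$. It is isotopic to the identity by linear interpolation. By lemma 2-2 (2) we pass from $\bar\omega$ to $\Psi_1^*\bar\omega$ in a zone $2\rho_1\le\rho\le\rho_2/2$. This fixes $\rho_1$. We call the resulting marginal form $\tilde\phi^\flat$.

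Consider the map equal to $\Psi_1(\bar s,y)$ on $Q_1$ and to the identity on $Q\setminus Q_1$. Let $Q_2$ be the preimage of $\{s\le2\}$. On $Q_2$ the map is a $y$-preserving diffeomorphism onto $\{s\leq 2\}$ which does not increase $s$. We extend it along the lines $y=\text{const}$ to a diffeomorphism $\Psi$ of $Q$, equal to the identity near $\partial Q$. Then
$$\tilde\phi^\flat=\Psi^*\phi^\flat_\omega\quad\text{on }B^3(2\rho_1)\times Q_2 .$$
By proposition 4-1 (4) we have $F\circ\Psi\le F+1$ everywhere. On the support of $h$ we have $F\circ\Psi<-\Lambda$ and $F=0$.

Let $\chi(\rho)$ rise from $0$ at $\rho=\frac12$ to $1$ near $\rho=1$, with $0\le\chi'\le3$. Outside $\Psi^{-1}(Z)$ we define
$$\phi'=\tilde\phi^\flat+r^2d(f\sigma),\qquad f=\rho^3/3+(1-\chi)\,\hat F\circ\Psi+\chi\,(\hat F+h).$$
For $\rho<\rho_1$ we have $d(f\sigma)=v$. For $\rho\ge\rho_1$,
$$f_\rho=\rho^2+\chi'\Big(\frac{F-F\circ\Psi}{24}+h\Big)+o(1)\ \ge\ \frac{\rho^2}2+o(1).$$

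We measure forms in the coframe $(dx,\lambda\,ds,dy)$. The form $d(f\sigma)$ is bounded, because $d\bar s=l\,ds$ and $l\le\lambda$. The derivatives of $\log\lambda$ in $x$ and $y$ are $O(\log T)$, and its derivative in $s$ does not occur in $\tilde\phi^\flat$. So, by the proof of lemma 2-2, $\tilde\phi^\flat$ is carried to $\phi^\flat$ by a linear map which, together with its inverse, is bounded by a fixed power of $C\log T$. Since $r^2(\log T)^n\to0$ for every $n$, lemma 2-1 (2) shows that $\phi'$ is definite for small $r$.

Interpolating linearly, we find a diffeomorphism $\widetilde\Psi$ of $B^3\times Q$ which preserves $x$, equals $\Psi$ for $\rho\le2\rho_1$, and is the identity near the boundary. Then $\widetilde\Psi_*\phi'$ is a closed $G_2$ structure on $(B^3\times Q)\setminus Z$, and it equals $\phi$ near the boundary.

It remains to compare homotopy classes. Both $\widetilde\Psi_*\phi'$ and $\phi^+$ are a marginal form plus $r^2$ times a perturbation. They remain definite as this coefficient decreases towards $0$. So their difference class in $\pi_7(\mathbb{RP}^7)=\mathbb Z$ depends only on the two marginal forms. These agree near the boundary, and their planes $A$ are transverse to the fibres $x=\text{const}$. The relevant component of the space of such marginal forms retracts onto the space of triples. Hence the difference class comes from the finite group $\pi_7(SO(3))$, and it is zero. ∎

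### §5-2. Proof of theorem 1-2

Take the model of proposition 4-1 with $\Lambda=2000K$, and regard $W$ as a subset of $M$. The proposition is invariant under $\phi_\delta\mapsto-\phi_\delta$, $x\mapsto-x$. So after rescaling $a$ by a positive factor we may assume that $a|_W=e$. We orient $M$ by $\phi_\delta$. This is the orientation in the theorem, if $\varsigma_m$ denotes the sign of $\langle e\cup p_1,[X_m]\rangle$. We also write $e$ for the class on $M$ which is supported in $W$ and restricts to $e$.

Since $W$ is simply connected and has the homotopy type of a 6-complex, any two $G_2$ structures on $W$ with the same orientation are homotopic. So the given $G_2$ structure is homotopic to one which equals $\phi_{\delta_0}$ on $W$. We apply proposition 3-2 with the class $\delta_0e$. Replacing $\phi_{\delta_0}$ by $\phi_\delta$ on $W$, we obtain closed forms $\phi$ in the classes $\delta e$, definite outside a fixed finite set of boxes.

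*Step 1: a strip for each box.* We assign to the boxes disjoint substrips of $Q_0$, given by small balls in $B^3$. In a box $D\times B$, take a smaller cube $D'$ containing the support of $g$ in its interior. Let $x^0$ be a corner of $D'$. Choose an oriented immersion $\iota:[3,\infty)\times B^3(2)\to B$, entering through $\partial B$ at $s=3$, such that:

- for $s\ge4$ it is 1-periodic and embeds a solid torus, and it is injective on $\{s\le4.8\}$;
- the support of $\chi$ lies in $\iota([4.1,4.3]\times B^3(\frac14))$;
- on $4.5\le s\le4.7$ it is a translate of $(s,y)\mapsto(cs,c'y)$, with $c'/c$ small.

Such an immersion is obtained from a thin solid torus with a tail, by expanding a small piece of the torus over the support of $\chi$.

Join the centre of the end $s=2$ of the substrip to the point $(x^0,\iota(3,0))$ by an arc in $U\cup(M\setminus W)$. We take these arcs disjoint, and away from $\{0\}\times Q_0$ and the boxes except at their ends. At the two ends we have coordinates $(x,s,y)$ in which $\phi=\phi_\omega$; in the box we translate $x$ by $x^0$ and take $\omega=\iota^*\omega^0$.

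The group $G_2$ is connected and acts transitively on directions. So we can extend the coordinates and the triple along the arc in such a way that $\phi=\phi_\omega$ at the points of the arc. Then $\phi-\phi_\omega$ has a primitive which vanishes to second order along the arc, and identically near its ends. By a cut-off we make $\phi=\phi_\omega$ near the arc. This is a $C^0$-small exact change, independent of $\delta$.

Finally we narrow the strip in the $y$-directions for $s<4$. We obtain a triple $\omega$ on $[0,\infty)\times B^3$ as in section 5-1.

The class $a-e$ vanishes on the union of $W$, the arcs and the boxes. We represent it by a closed form which vanishes near this union, and add $\delta$ times this form to $\phi$. For small $\delta$ this does not affect definiteness, and now $[\phi]=\delta a$.

*Step 2: concentrating the defect.* Let $\delta=r^3/24$. Enumerate the points of $(x^0+10r\mathbb Z^3)\cap D'$ as $x^0,\dots,x^n$, so that consecutive points are neighbours in the lattice. Then $n=O(r^{-3})$.

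Using a lattice-invariant partition of unity, we write $g$ as a sum of functions supported within $O(r)$ of the points $x^\nu$, with masses $w_\nu\le1000Kr^3$. We add to $\eta$ compactly supported 2-forms of size $O(r)$, so that $d\eta$ becomes the sum of the derivatives of the forms
$$\frac{w_\nu}{4\pi}\,k(\rho/r)\,\sigma\quad\text{centred at }x^\nu .$$
By the Poincaré lemma on balls of radius $3r$ and a cut-off, we make $\eta$ itself equal to this form for $|x-x^\nu|\le r$.

The new $\eta$ satisfies $|d\chi||\eta|\le C\epsilon_0+O(r)$ with an absolute constant $C$. We fix $\epsilon_0$ so that this keeps $\phi^+=\phi^0-d\chi\wedge\eta$ in a convex set of definite forms. Then $\phi$ is definite outside the sets $\{|x-x^\nu|\le r/2\}\times\operatorname{supp}\chi$.

*Step 3: threading.* Let $T=n+4.5$. We define a path $c(s)$ in $D'$ which starts at $x^0$ and moves along the segment from $x^\nu$ to $x^{\nu+1}$ while $s-\nu\in(4.5,4.7)$. It has the same profile each time, and is constant otherwise. We map $B^3\times Q$ to $M$ by
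$$(x,s,y)\mapsto\big(c(s)+rx,\ \iota(s,y)\big)\quad\text{for }s\ge3,$$
and by $(rx,s,y)$ for $s\le3$. Centres lying over the same point of $B$ are at distance more than $5r$, so this is an embedding. Its image contains all points of the box where $\phi$ is not definite.

Where $c$ moves, the shear $x\mapsto x+c(s)$ changes $\phi^0$ by
$$\sum dc_i\wedge(dy_j\wedge dy_k-dx_j\wedge dx_k),$$
in the Euclidean coordinates of the box. Here $dc=O(r)$. This form has a primitive which is linear in the coordinates transverse to the axis of the tube. We cut this primitive off within twice the size of the tube, and subtract its derivative. The change in $\phi$ is $O(c'/c)+O(r)$, so definiteness is kept.

Now the pull-back of $\phi/r$ has the form (5-1-1) outside $Z$. The function $h$ equals $-w_\nu\,\chi\circ\iota/4\pi r^3$ on the $\nu$-th turn. Thus $h\ge-80K\ge-\Lambda/24$.

We apply lemma 5-1-1 in each of the disjoint tubes. For small $r$ we obtain a closed $G_2$ structure on $M$ in the given homotopy class. The changes are supported in balls, so its cohomology class is still $\delta a$. We divide it by $\delta$. Before this division the form converges to a definite form on a fixed open set. So the final volume is at least a constant times $\delta^{-7/3}$. ∎

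## §6. 2-connected manifolds

We use the following facts on a closed 2-connected 7-manifold $M$ ([20], [8, §1]). The class $p_1(M)$ is divisible by $4$. Every splitting $H^4(M,\mathbb Z)=\mathbb Z\oplus G$ is induced by a connected sum decomposition of $M$.

Suppose that $S\in H_3(M)$ and $\Sigma\in H_4(M)$ satisfy $S\cdot\Sigma=1$ and $\langle p_1,\Sigma\rangle=\pm4m\ne0$. The Poincaré dual of $S$ and the annihilator of $\Sigma$ give such a splitting. Absorbing a homotopy sphere into the other summand, we get $M=M'\#X_m$, where $S$ and $\Sigma$ generate $H_3(X_m)$ and $H_4(X_m)$.

*Proof of theorem 1-3.* Since $p_1\ne0$, we have $b_3=b_4\ge1$. If $b_3=1$, we take for $S$ and $\Sigma$ generators modulo torsion. Then $\langle a,S\rangle\ne0$, and theorem 1-2 applies.

Let $b_3\ge2$. There are infinitely many primitive classes $\Sigma$ with $\langle p_1,\Sigma\rangle\ne0$. We choose one whose Poincaré dual is not proportional to $a$. Then $a$ does not vanish on the classes which have intersection number zero with $\Sigma$. So among the classes $S$ with $S\cdot\Sigma=1$, the number $\langle a,S\rangle$ takes both signs, while $m$ stays the same. Hence theorem 1-2 applies to both orientations of $M$. ∎

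**Corollary 6-1.** *Let $M$ be a closed oriented 2-connected 7-manifold with $b_3\ge2$ which admits a metric with holonomy $G_2$. Then every non-zero class $a\in H^3(M,\mathbb R)$ contains closed $G_2$ structures inducing the orientation, in every homotopy class. If $\langle a\cup p_1,[M]\rangle\ge0$, none of them is torsion-free.*

*Proof.* A torsion-free structure $\phi$ on $M$ has holonomy $G_2$, and it satisfies $\langle[\phi]\cup p_1,[M]\rangle<0$ for the orientation it induces [17, §10.2]. In particular $p_1\ne0$, and we apply theorem 1-3. ∎

*Remark.* The hypothesis $a\ne0$ enters through the period $\int_S\phi$ in lemma 4-3-1. This period is a non-zero multiple of the symplectic area of a disc with boundary on $L_0$. Our construction makes it arbitrarily small compared with the rest of the structure, but does not make it zero.
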